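# Connected sums that are not Lagrangian in $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fukaya and Irie classified the prime orientable three-manifolds that admit Lagrangian embeddings in $\mathbb C^3$. We extend their obstruction to connected sums, with no monotonicity assumption. In particular, $T^3\#T^3$ has no Lagrangian embedding in $\mathbb C^3$. Neither does any sum of two or more manifolds with $b_1\ge2$ and nonzero Alexander polynomial.

## 1. Introduction

Three-manifolds are closed, connected and oriented. "Embeds" means "admits a Lagrangian embedding in $\mathbb C^3$".

**Known results.**

- By the theorem of Fukaya [F1] and Irie [I], a *prime* three-manifold embeds if and only if it is $S^1\times\Sigma_g$ with $g\ge0$. Y. Li [YL] extended the method to other ambient manifolds.
- Every $Y\#(S^1\times S^2)$ embeds (Ekholm–Eliashberg–Murphy–Smith [EEMS]).
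- For *monotone* embeddings, primeness can be dropped (Evans–Kędra [EK], Damian [D]).
- S. Li [SL2] showed that nontrivial connected sums of spin aspherical manifolds of *even* dimension $n$ are not Lagrangian in $\mathbb C^n$.

The papers [SL1, SL2] describe the three-dimensional problem as wide open, and [SL1] singles out $T^3\#T^3$ and sums of hyperbolic manifolds.

**New results.** Let $\widehat{\mathbb CG}$ denote the completion of a group algebra at its augmentation ideal. Call a three-manifold $M$ with $G=\pi_1M$ *admissible* if $b_1(M)\ge2$ and $H^1(G;\widehat{\mathbb CG})=0$.

By Lemma 4.1, $M$ is admissible if $b_1(M)\ge 2$ and its multivariable Alexander polynomial is nonzero. This includes all fibred manifolds with $b_1\ge2$. In particular it includes $S^1\times\Sigma_g$ for $g\ge1$ and, by [Ag], a finite cover of every hyperbolic manifold.

**Theorem A.** *Let $r\ge2$, let $M_1,\dots,M_r$ be admissible, and let $b_1(N)=0$. Then $M_1\#\cdots\#M_r\#N$ does not embed.*

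**Theorem B.** *Let $M$ be aspherical and $b_1(N)=0$. If $M\#N$ embeds, then $M\cong S^1\times\Sigma_g$.*

The case $N=S^3$ of Theorem B is the Fukaya–Irie obstruction. Together with [EEMS], the two theorems give the following.

**Corollary C.**

1. *A connected sum of $r\ge2$ manifolds $S^1\times\Sigma_{g_i}$ embeds if and only if some $g_i=0$. In particular $T^3\#T^3$ does not embed.*
2. *A three-manifold whose prime summands are all admissible embeds if and only if it is $S^1\times\Sigma_g$.*
3. *A three-manifold with $b_1=1$ embeds if and only if it has an $S^1\times S^2$ summand.*

This is not a complete classification. We do not settle $(S^1\times\Sigma_g)\#N$ for $g\ge1$ and $N\neq S^3$ a rational homology sphere. We also do not treat sums with several aspherical summands of positive $b_1$, one of which is not admissible.

**Method.** Holomorphic disks deform the noncommutative Chern–Simons potential of $L$. We show that, for the sums in Theorem A, the deformed Jacobi algebra modulo torsion is always nonzero and has trivial centre (§§2–4). This yields a bounding cochain with noncommutative coefficients and non-torsion Floer cohomology, contradicting displaceability (§5). Theorem B is proved independently in §6.

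The results on holomorphic curves that we use are quoted at the start of §5 and §6. Noncommutative bounding cochains appear in [CHL], and deformations of based loop algebras in [SL1, SL2]. Section 2 draws on Anick's inert relations, including his treatment of connected linking diagrams [An], and on point modules [ATV]. Section 6 combines Fukaya's degree argument with Damian's use of covering spaces.

## 2. A theorem on graded free products

Algebras are over $\mathbb C$. Graded algebras are connected, with finite-dimensional pieces. Tensors act on bimodules by $(u\otimes v)\cdot m=umv$.

Call a graded algebra $A$ *good* if $\dim A_1\ge2$ and there are a skew field $K$ and **injective** linear maps $\lambda_{k,l}:A_{l-k}\to K$, for $0\le k\le l$, such that
$$\lambda_{k,k}(1)=1,\qquad \lambda_{k,l}(a)\lambda_{l,m}(b)=\lambda_{k,m}(ab).$$
Good algebras are domains. An algebra with $\dim A_1\ge 2$ that embeds in a skew field is good.

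**Theorem 2.1.** *Let $B=A^1*\cdots*A^r$ be a free product of $r\ge2$ good algebras, and let $d\ge2$. For $i\ne j$, let $p_{ij}\in B_d$ be a combination of reduced words beginning in $A^i_+$ and ending in $A^j_+$. Assume that the directed graph with edges $\{(i,j):p_{ij}\neq0\}$ is strongly connected. Put*
$$w_i=\sum_{j\ne i}(p_{ij}-p_{ji}),\qquad Q=B/(w_2,\dots,w_r).$$
*Then:*

*(a) $Q$ is good.*

*(b) The centre of $Q$ is $\mathbb C$.*

*(c) Let $B'=B*A'$ with $A'$ any graded algebra. Let $I'\subset B'$ be the ideal generated by the $w_j$, and $V$ a graded complement to $I'$. Then multiplication $\bigoplus_{j\ge2}B'\otimes w_j\otimes V\to I'$ is bijective.*

Note that $\sum_i w_i=0$. Killing the other factors gives retractions $\pi_i:Q\to A^i$.

We use Cohn's free fields [Co2, Chapters 4–5]. Finitely many skew fields over $\mathbb C$ embed in a common one. For a skew field $D$ and symbols $g$, the ring $R=D*_{\mathbb C}\mathbb C[\text{free group on }g]$ is a free ideal ring. Universally inverting its full matrices gives a skew field $D\langle g\rangle\supset R$, with these properties.

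- **(U1)** A square matrix over $R$ that becomes invertible over some skew field is invertible over $D\langle g\rangle$.
- **(U2)** A skew field obtained from $R$ by repeated universal inversion of square matrices is $D\langle g\rangle$. In particular $D\langle g\rangle\langle g'\rangle=D\langle g,g'\rangle$.
- **(U3)** A derivation from $D\langle g\rangle$ to a bimodule, vanishing on $D$, can be prescribed arbitrarily on $g$.

For (U2), note that by Cramer's rule such a field is a single universal localization of $R$. By (U1) it maps to $D\langle g\rangle$, and this map is onto because $R$ generates $D\langle g\rangle$ as a skew field.

### Step 1: a generic solution

Let $D$ contain the targets of the maps $\lambda^i$ attached to the $A^i$. Write $g_k=(g_{k,2},\dots,g_{k,r})$ and $g_{k,1}=1$. Let $K=D\langle g_0,\dots,g_{d-1}\rangle$.

Given elements $g_{k,i}\in K^\times$ for all $k\ge0$, define
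$$\lambda_{k,l}(a)=g_{k,i}^{-1}\lambda^i_{k,l}(a)\,g_{l,i}\qquad(a\in A^i_{l-k}),$$
and extend multiplicatively to $B$. We choose the $g_k$ recursively so that
$$\lambda_{k,k+d}(w_i)=0,\qquad K=D\langle g_k,\dots,g_{k+d-1}\rangle\qquad\text{for all }k,i.\tag{2.1}$$

Suppose the second equality holds for $k$. Put
$$E=D\langle g_{k+1},\dots,g_{k+d-1}\rangle,\qquad \varphi_i=g_{k,i}^{-1},$$
so that $K=E\langle\varphi\rangle$. Let $\psi_j=g_{k+d,j}$ be the unknowns. Then $\lambda_{k,k+d}(p_{ij})=\varphi_ih_{ij}\psi_j$ with $h_{ij}\in E$.

*If $p_{ij}\ne0$ then $h_{ij}\ne0$.* A reduced word $a_1\cdots a_s$ with homogeneous letters $a_t\in A^{i_t}_+$ contributes
$$\lambda^{i_1}(a_1)\gamma_1\lambda^{i_2}(a_2)\cdots\gamma_{s-1}\lambda^{i_s}(a_s),\qquad \gamma_t=g_{m_t,i_t}\,g_{m_t,i_{t+1}}^{-1},$$
where $m_1<\dots<m_{s-1}$. The sequence $(\gamma_t)$ determines the types and degrees of the letters. By the normal form in a free product, the spaces $D\gamma_1D\cdots\gamma_{s-1}D$ are independent, and each is isomorphic to $D^{\otimes s}$. Since the $\lambda^i$ are injective, the claim follows.

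The equations $\lambda_{k,k+d}(w_i)=0$ read $X\psi=0$, or equivalently $\varphi X'=0$, where for $i\neq j$
$$X_{ij}=\varphi_ih_{ij},\quad X_{jj}=-\sum_{i\ne j}\varphi_ih_{ij},\qquad X'_{ij}=h_{ij}\psi_j,\quad X'_{ii}=-\sum_{j\ne i}h_{ij}\psi_j .$$
Let $X_{(l)}$ denote $X$ with row and column $l$ deleted.

*Every $X_{(l)}$ is invertible over $K$.* By strong connectivity, we can number the vertices by distinct integers $n_i$ so that $l$ comes first and every other vertex has an in-neighbour with a smaller number. Specialize $\varphi_i$ to $t^{n_i-n_1}\in E((t))$. Divide each column by its lowest power of $t$ and set $t=0$. The result is triangular with nonzero diagonal. Now apply (U1).

The rows of $X$ sum to zero. Hence $X\psi=0$ has a unique solution in $K$ with $\psi_1=1$. Each $\psi_l$ is nonzero, because $X_{(l)}$ is invertible. For this solution,
$$\Lambda:=X\operatorname{diag}(\psi)=\operatorname{diag}(\varphi)X',\tag{2.2}$$
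so $\Lambda_{(1)}$ and $X'_{(1)}$ are invertible too.

Let $S$ be the ring generated over $E$ by invertible elements $\varphi_i,\psi_i$ $(i\ge2)$, subject to $X\psi=0$, with $X_{(1)}$ and $X'_{(1)}$ inverted. Eliminating $\psi$ presents $S$ as an iterated universal localization of $E*\mathbb C[\text{free group on }\varphi]$. Hence $K$ is a universal localization of $S$. Eliminating $\varphi$ instead presents $S$ as an iterated universal localization of $E*\mathbb C[\text{free group on }\psi]$. By (U2), $K=E\langle\psi\rangle$. This proves (2.1), and $\lambda$ descends to $Q$.

### Step 2: the generic solution is faithful

**Lemma 2.2.** *Let $n\ge1$, and suppose all $\lambda_{k,l}$ with $l-k<n$ are injective on $Q$. Let $f\in Q_n$. Suppose that, for some $k$, the element $\lambda_{k,k+n}(f)$ is killed by every derivation from $K$ to a free $K$-bimodule that vanishes on $D$. Then $f\in A^1$.*

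*Proof.* Let $\partial_i:B\to Q\otimes Q$ be the derivation that sends $a\in A^i$ to $a\otimes1-1\otimes a$ and kills the other factors. Consider the free $K$-bimodule on symbols $[m,i]$ with $i\ge2$, and call $m$ the *level* of $[m,i]$. For homogeneous $f\in B$ put
$$\nabla_kf=\sum_{i\ge2}\ \sum_{u\otimes v\text{ in }\partial_if}\lambda_{k,m}(u)\,[m,i]\,\lambda_{m,k+\deg f}(v),\qquad m=k+\deg u .$$
For a derivation $\delta$ vanishing on $D$, the element $\delta\lambda_{k,k+\deg f}(f)$ is the image of $\nabla_kf$ under $[m,i]\mapsto g_{m,i}^{-1}\delta g_{m,i}$.

The element $\nabla_mw_j$ involves only the levels $m,\dots,m+d$. Its extreme parts are
$$\sum_i[m,i]\Lambda_{ij}\qquad\text{and}\qquad\sum_i\Lambda_{ji}[m+d,i],\tag{2.3}$$
where $\Lambda$ is the matrix (2.2) at position $m$.

Represent $f$ in $B$. Since $\Lambda_{(1)}$ is invertible, subtracting multiples of the $\nabla_mw_j$ reduces $\nabla_kf$ to the levels $k,\dots,k+d-1$. By (2.1) and (U3), some $\delta$ sends the symbols of these levels to a free basis. So the hypothesis gives
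$$\nabla_kf=\sum_{k\le m\le k+n-d}\ \sum_{j\ge2}\zeta_{m,j}\cdot\nabla_mw_j,\qquad\zeta_{m,j}\in K\otimes K .$$

Compare the terms of level $m+d$. By (2.3) and descending induction on $m$, we get $\zeta_{m,j}\in K\otimes\operatorname{im}\lambda_{m+d,k+n}$. Comparing level $m$, with ascending induction, gives $\zeta_{m,j}\in\operatorname{im}\lambda_{k,m}\otimes K$. So $\zeta_{m,j}$ lies in the tensor product of the two images.

Now $\nabla_k(uw_jv)=\lambda(u)(\nabla_mw_j)\lambda(v)$ for $m=k+\deg u$. We may therefore change the representative of $f$ so that $\nabla_kf=0$. Injectivity in lower degrees then gives, for $i\ge2$,
$$\partial_if=f_i'\otimes1-1\otimes f_i'',\qquad\lambda_{k,k+n}(f_i'')=0 .$$
Since $\sum_i\partial_if=f\otimes1-1\otimes f$, the first equality also holds for $i=1$, with $f=\sum_if_i''$.

The image of $\partial_if$ in $Q\otimes_{A^i}Q$ is zero. Applying $u\otimes v\mapsto\pi_i(u)v$ gives $f_i''=\pi_i(f_i')\in A^i$. As $\lambda$ is injective on $A^i_n$, we get $f_i''=0$ for $i\ge2$. ∎

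### Step 3: proof of Theorem 2.1

(a) Use induction on the degree. If $\lambda_{k,k+n}(f)=0$, then $f\in A^1$ by Lemma 2.2, so $f=0$. Also $Q_1=B_1$.

(b) Let $f\in Q_n$ be central, with $n\ge1$. Choose independent $x,y\in A^1_1$. Write $x_k=\lambda_{k,k+1}(x)$, $y_k=\lambda_{k,k+1}(y)$ and $f_k=\lambda_{k,k+n}(f)$. Centrality gives $f_0x_n=x_0f_1$ and $f_0y_n=y_0f_1$. Hence
$$uf_0=f_0u',\qquad u=x_0y_0^{-1}\in D\setminus\mathbb C,\quad u'=x_ny_n^{-1}\in D .$$
So $u\,\delta f_0=\delta f_0\,u'$ for every $\delta$ as in Lemma 2.2.

If $\delta f_0\ne0$, its left tensor factors span a nonzero finite-dimensional subspace of $K$ that is stable under left multiplication by $u$. An eigenvector would give $u\in\mathbb C$. Thus $\delta f_0=0$, and $f\in A^1$. By symmetry $f\in A^2$, so $f=\pi_1(f)=0$.

(c) Surjectivity follows from $B'=V+I'$ by induction on degree.

For injectivity, regard $\partial_i$ as a derivation $B'\to B'\otimes Q'$, where $Q'=Q*A'$. The terms of $\partial_i(uw_jv)$ have degree at most $d+\deg v$ in the right factor. The part of exactly that degree is $u\otimes\tilde\Lambda_{ij}v$, where $\tilde\Lambda$ is the matrix over $Q_d$ with $\lambda(\tilde\Lambda)=\Lambda$.

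By (a), $\tilde\Lambda_{(1)}$ acts injectively on columns over $Q$. It therefore acts injectively on columns over the free left $Q$-module $Q'$. So in a relation $\sum u_{j,v}w_jv=0$, with $v$ running over a homogeneous basis of $V$, the coefficients with $\deg v$ maximal vanish. ∎

## 3. Deforming a sum of potentials

For complete algebras, ideals and spans are taken closed, and tensor and free products are completed. All complete spaces in this section are inverse limits of finite-dimensional ones. So continuous linear maps have closed image, and continuous surjections have continuous sections.

Write $\operatorname{tr}:A\to\operatorname{Cyc}A=A/[A,A]$. Let $F=\mathbb C\langle\!\langle x_\alpha\rangle\!\rangle$, with maximal ideal $\mathfrak m$. For $\Phi\in\operatorname{Cyc}F$, let $\partial_\alpha\Phi$ be its cyclic derivatives and $(\partial\Phi)$ the ideal they generate. Suppose the variables are split into $r\ge2$ groups, generating subalgebras $F_i$. We write $\alpha\in i$ if $x_\alpha$ is in the $i$th group.

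**Theorem 3.1.** *Let $\Phi_i\in\operatorname{Cyc}F_i$ have order at least $3$, and put $\hat B_i=F_i/(\partial\Phi_i)$. Assume that:*

*(i) $\operatorname{gr}\hat B_i$ is good;*

*(ii) every continuous right-module map $(\hat B_i)_+\to\hat B_i$ is a left multiplication.*

*Let $\Phi\in(\operatorname{Cyc}F)[[T]]$ be any potential with $\Phi\equiv\sum\Phi_i \pmod T$. Let $\mathcal Q$ be the quotient of $F[[T]]/(\partial\Phi)$ by its $T$-torsion. Then:*

*(a) This torsion is killed by a single power $T^q$.*

*(b) $\mathcal Q\neq0$, and its centre is $\mathbb C[[T]]$.*

*(c) If $\nu\in\mathcal Q\otimes_{\mathbb C[[T]]}\mathcal Q$ satisfies $\nu\cdot(x_\alpha\otimes1\pm1\otimes x_\alpha)=0$ for some $\alpha$, then $\nu=0$.*

**Notation.** In a free product of augmented algebras, $\operatorname{Cyc}$ is the direct sum of a part coming from the single factors and the spaces of cyclically reduced words of length at least $2$. Given a partition $\mathcal P$ of the factors, each element splits into a *$\mathcal P$-pure* part, whose words each lie in one block, and a *$\mathcal P$-mixed* part.

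Let $p_{ij}(W)$ be the sum of the rotations of $W$ that begin in factor $i$ and end in factor $j\ne i$. For a set $S$ of factors put
$$\Omega_SW=\sum_{i\in S,\ j\notin S}\big(p_{ij}(W)-p_{ji}(W)\big).$$
This is additive in $S$ and has zero trace. It commutes with factorwise homomorphisms and with grouping factors into blocks. In $F$ we have
$$\Omega_S\Phi=\sum_{\alpha\in S}[x_\alpha,\partial_\alpha\Phi].$$

### Step 1: a normal form

Write $\Phi=\sum_eT^e\Phi^e$, and put
$$\hat B=F/(\partial\Phi^0),\qquad B=\operatorname{gr}\hat B=\operatorname{gr}\hat B_1*\cdots*\operatorname{gr}\hat B_r.$$
We apply a convergent sequence of changes of variables, each equal to the identity modulo $(T)+\mathfrak m^2$. By the chain rule, these do not affect the conclusions.

Throughout, we keep a partition $\mathcal P$ of $\{1,\dots,r\}$ and a list of sets $S_j$, each contained in a block, with two properties.

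1. $\Omega_{S_j}\Phi=T^{e_j}\tilde w_j$ with $e_j\ge1$. The image of $\tilde w_j$ in $\hat B$ has a leading form $w_j\in B$ involving only the block that contains $S_j$.
2. $Q=B/(w_j)_j$ is a free product of good algebras $Q_J$, $J\in\mathcal P$. It is obtained from $B$ by successive applications of Theorem 2.1.

Initially the blocks are singletons and the list is empty.

We treat the pairs $(e,d)$ with $e\ge1$, $d\ge2$ in lexicographic order. On reaching $(e,d)$, the terms $\Phi^0,\dots,\Phi^{e-1}$ are $\mathcal P$-pure, and the $\mathcal P$-mixed part of $\Phi^e$ has order at least $d$ in $\operatorname{Cyc}\hat B$. Let $W\in\operatorname{Cyc}B$ be the degree $d$ term of this mixed part, and $\bar W$ its image in $\operatorname{Cyc}Q$. Let $\mathcal P'$ be the finest coarsening of $\mathcal P$ for which $\bar W$ is pure.

*Removing the terms that vanish in $Q$.* The $\mathcal P'$-mixed part $W'$ of $W$ vanishes in $\operatorname{Cyc}Q$. So $W'=\sum_j\operatorname{tr}(u_jw_j)$ with $\deg u_j=d-\deg w_j$. Since $\operatorname{tr}w_j=0$, we may assume $\deg u_j\ge1$. Lift the $u_j$ to homogeneous elements of $F$, and define a derivation $v$ by
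$$v(x_\alpha)=\sum_{j:\ \alpha\in S_j}T^{e-e_j}[u_j,x_\alpha].$$
Then $v\Phi=T^e\sum_j\operatorname{tr}(u_j\tilde w_j)$.

The derivation $v$ raises the degree in $x$, and on each $F_i$ it is a commutator with a fixed element. Modulo $T$ it therefore descends to $\hat B$, where it raises the order. Replace $\Phi$ by $\exp(-v)\Phi$. This leaves $\Phi$ unchanged modulo $T^e$. It changes the image of $\Phi^e$ in $\operatorname{Cyc}\hat B$ by $-W'$ plus terms of order greater than $d$. So the existing $w_j$ are unchanged, and $W$ is now $\mathcal P'$-pure.

*Merging blocks.* Suppose a block of $\mathcal P'$ is the union of $s\ge2$ blocks $J_1,\dots,J_s$ of $\mathcal P$. We claim that the elements $p_{J_aJ_b}(\bar W)$ satisfy the connectivity hypothesis of Theorem 2.1.

Split $J_1,\dots,J_s$ into two nonempty families. Let $\bar W_m$ be the part of $\bar W$ that passes $m$ times from the first family to the second. By the choice of $\mathcal P'$, some $\bar W_m$ with $m\ge1$ is nonzero. The sum of the $p_{J_aJ_b}(\bar W)$, with $J_a$ in the first family and $J_b$ in the second, has trace $\sum m\bar W_m\neq0$. This proves the claim.

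For each such block, add $J_2,\dots,J_s$ to the list, with exponent $e$ and leading forms $\Omega_{J_a}W$. Then replace $\mathcal P$ by $\mathcal P'$. Properties 1 and 2 persist, by Theorem 2.1(a).

*Passing to the limit.* There are at most $r-1$ mergers in total. So $\deg u_j\to\infty$ as $d\to\infty$, and for fixed $e$ the process converges.

The mixed part of $\Phi^e$ then vanishes in $\operatorname{Cyc}\hat B$, so it equals $\sum\operatorname{tr}(u_\alpha\partial_\alpha\Phi^0)$ for some $u_\alpha\in F$. The substitution $x_\alpha\mapsto x_\alpha-T^eu_\alpha$ removes it without changing the $w_j$. We then pass to $e+1$.

As $e\to\infty$ all these changes tend $T$-adically to the identity. In the limit, **$\Phi$ is $\mathcal P$-pure and properties 1 and 2 hold.**

### Step 2: the syzygies at $T=0$

Let $\rho_\alpha=\partial_\alpha\Phi^0$, and let $\bar w_j\in F$ be the reduction of $\tilde w_j$ modulo $T$. Let $\mathcal E$ be the free $F$-bimodule on symbols $s_\alpha,s_j$. Define $\delta:\mathcal E\to F$ by $\delta s_\alpha=\rho_\alpha$ and $\delta s_j=\bar w_j$. Call the elements $\delta(\zeta)\zeta'-\zeta\,\delta(\zeta')$ *trivial syzygies*.

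**Claim.** *We have $\operatorname{gr}(F/\delta\mathcal E)=Q$. The bimodule $\ker\delta$ is generated by the trivial syzygies and the elements $\sigma_i=\sum_{\alpha\in i}[x_\alpha,s_\alpha]$.*

First consider only the relations $\rho_\alpha$. Write $\rho_\alpha=\sum_\beta\rho_{\alpha\beta}x_\beta$. By cyclic symmetry, $\rho_\beta=\sum_\alpha x_\alpha\rho_{\alpha\beta}$. These are the defining relations of the right module $(\hat B_i)_+$ on the generators $x_\alpha$. Hypothesis (ii) therefore says that, for $\alpha,\beta\in i$ and $u_\alpha\in \hat B_i$,
$$\sum_\alpha u_\alpha\rho_{\alpha\beta}=0\ \text{ for all }\beta\quad\Longrightarrow\quad u_\alpha=ux_\alpha\ \text{ for some }u .$$
The same holds for $u_\alpha\in\hat B$, since $\hat B$ is topologically free as a right $\hat B_i$-module.

Let $\zeta\in\sum u_\alpha s_\alpha+\mathcal E\mathfrak m$ be a syzygy. Then $\sum_\alpha u_\alpha\rho_{\alpha\beta}=0$ in $\hat B$ for all $\beta$. After subtracting left multiples of the $\sigma_i$, we may assume $u_\alpha\in(\partial\Phi^0)$. After subtracting trivial syzygies, we may assume $\zeta=\sum\zeta_\beta x_\beta$. Each $\zeta_\beta$ is again a syzygy, because $F$ is free. Iterating proves the claim in this case.

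Now add the $\bar w_j$, one merger at a time. Let $\mathfrak A$ be the quotient of $F$ by the old relations. Apply Theorem 2.1(c) to $\operatorname{gr}\mathfrak A$, and lift a homogeneous basis of $V$ to $F$, with closed span $\hat V$. With $j$ running over the new relations, we get
$$\mathfrak A=\hat V\oplus\bigoplus_j\mathfrak A\otimes\bar w_j\otimes\hat V .\tag{3.1}$$
The second summand is a left ideal, and (3.1) shows that it is also a right ideal. So it is the ideal generated by the new relations. This gives the statement about $\operatorname{gr}$.

By (3.1), modulo trivial syzygies and terms in the old symbols, every element of $\mathcal E$ has the form $\sum a_{j,v}s_jv$, with $v$ in the basis of $\hat V$. For a syzygy, (3.1) forces the $a_{j,v}$ to vanish in $\mathfrak A$. Trivial syzygies then rewrite it in the old symbols alone. The claim follows by induction.

### Step 3: proof of Theorem 3.1

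Define $\tilde\delta:\mathcal E[[T]]\to F[[T]]$ by $s_\alpha\mapsto\partial_\alpha\Phi$ and $s_j\mapsto\tilde w_j$.

The indicator function of $\{i\}$ is an integer combination of the indicator functions of the $S_j$ and of the final blocks $J$. Since $\Omega_J\Phi=0$, we get
$$\tilde\delta\sigma_i=\Omega_{\{i\}}\Phi=\sum_jn_{ij}T^{e_j}\tilde w_j,\qquad n_{ij}\in\mathbb Z .$$
As $e_j\ge1$, the element $\sigma_i-\sum_jn_{ij}T^{e_j}s_j$ lifts $\sigma_i$ to $\ker\tilde\delta$. Trivial syzygies lift too. By the Claim, all of $\ker\delta$ lifts.

If $Tf=\tilde\delta\zeta$, subtract from $\zeta$ a lift of its reduction and divide by $T$. This shows $f\in\operatorname{im}\tilde\delta$. So $F[[T]]/\operatorname{im}\tilde\delta$ is torsion-free, and hence equals $\mathcal Q$. This proves (a), with any $q\ge\max e_j$, and shows that $\operatorname{gr}(\mathcal Q/T)=Q\ne0$.

The centre of $Q$ is $\mathbb C$. If $\mathcal P$ has one block, this is Theorem 2.1(b). Otherwise, for each block $J$ we have $Q=Q_J\oplus(Q_J\otimes U\otimes Q_J)$ as a $Q_J$-bimodule, for some vector space $U$. Commutation with $x_\alpha\in Q_J$ is injective on the second summand, as one sees from the top degree in the left factor. So a central element lies in every $Q_J$, and is a scalar.

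Taking leading forms, the centre of $\mathcal Q/T$ is $\mathbb C$. As $\mathcal Q$ is torsion-free, (b) follows.

Finally, $x_\alpha$ is a non-zero-divisor in $Q$, because $Q$ is free on each side over the domain $Q_J$ containing $x_\alpha$. For (c), suppose $\nu\neq0$. Divide it by the largest possible power of $T$, reduce modulo $T$, and take its leading form in $Q\otimes Q$. The part of top degree in the left factor gives a contradiction. ∎

## 4. The potential of a three-manifold

**Lemma 4.1.** *If $b=b_1(M)\ge2$ and the Alexander polynomial of $M$ is nonzero, then $M$ is admissible.*

*Proof.* Let $G=\pi_1M$ and $R=\mathbb C[\mathbb Z^b]$. Let $I_G\subset\mathbb CG$ and $I\subset R$ be the augmentation ideals, and let $S$ be the $I$-adic completion of $R$.

The kernel of the surjection $I_G\otimes_{\mathbb CG}R\to I$ is $H_1(M;R)$, which is torsion by hypothesis. So
$$Z^1(G;S)=\operatorname{Hom}_R(I,S)=S,$$
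where the last equality uses $b\ge2$. Hence $H^0(G;S)=H^1(G;S)=0$.

We have $\widehat{\mathbb CG}=\hat U(\mathfrak g)$, where $\mathfrak g$ is the Malcev Lie algebra. By the Poincaré–Birkhoff–Witt theorem, it is topologically free over $\hat U([\mathfrak g,\mathfrak g])$. So it has a complete filtration by $G$-submodules whose successive quotients are sums of copies of $S$. The lemma follows. ∎

Give $M$ a metric. Let $a_\alpha$ be a basis of harmonic $1$-forms, and $a_\alpha^*$ the dual basis of harmonic $2$-forms. Let $\Pi$ be harmonic projection and $P$ the Green homotopy, so that $dP+Pd=1-\Pi$. Define $\mathsf b(x)\in\Omega^1(M)\hat\otimes\,\mathfrak m$ recursively by
$$\mathsf b=\sum a_\alpha x_\alpha-P(\mathsf b^2),$$
and put
$$\Phi_M=CS(\mathsf b)=\int_M\operatorname{tr}\big(\tfrac12\mathsf b\,d\mathsf b+\tfrac13\mathsf b^3\big).$$
This has order at least $3$.

Write $\Pi(\mathsf b^2)=\sum a_\alpha^*\rho_\alpha$. The curvature $\mathsf R=d\mathsf b+\mathsf b^2$ satisfies
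$$\mathsf R=\sum a_\alpha^*\rho_\alpha+P(\mathsf R\mathsf b-\mathsf b\mathsf R).$$
So $\mathsf R$ has coefficients in the ideal $(\rho_\alpha)$, and it pairs to zero with coexact $1$-forms. The first variation of $CS$ is $\int\operatorname{tr}(\delta\mathsf b\,\mathsf R)$, so $\partial_\alpha\Phi_M=\rho_\alpha$.

By Chen's theorem [Ch], $F/(\partial\Phi_M)\cong\widehat{\mathbb C\pi_1M}$. The associated graded algebra is an enveloping algebra [Q], and so it embeds in a skew field [Co1]. A right-module map from the augmentation ideal is a $1$-cocycle of $\pi_1M$, and coboundaries correspond to left multiplications. Therefore **if $M$ is admissible, $\Phi_M$ satisfies (i) and (ii) of Theorem 3.1.**

**Lemma 4.2.** *Let $L=M_1\#\cdots\#M_r\#N$ with $b_1(N)=0$. Then $\Phi_L$ equals $\Psi=\sum\Phi_{M_i}$ after a change of variables.*

*Proof.* Choose smooth degree-one collapse maps $f_i:L\to M_i$ whose differentials have disjoint supports. Put $\mathsf b'=\sum f_i^*\mathsf b_{M_i}$. Then $CS(\mathsf b')=\Psi$, and the curvature $\mathsf R'$ has coefficients in $\mathfrak j=(\partial\Psi)\subset\mathfrak m^2$.

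Both facts are preserved by formal gauge transformations. Working degree by degree, we may thus assume $P\mathsf b'=0$. Then
$$\mathsf b'=\sum a_\alpha y_\alpha-P(\mathsf b'^2)+P\mathsf R',$$
where $x\mapsto y$ is a change of variables. So $\mathsf b'-\mathsf b_L(y)$ is coexact, with coefficients in $\mathfrak j$. The first variation of $CS$ at $\mathsf b_L(y)$ vanishes in coexact directions. Hence
$$\Delta:=\Phi_L(y)-\Psi\in\operatorname{tr}(\mathfrak j^2).$$

We finish with Moser's argument. Since $\mathfrak j\subset\mathfrak m^2$, we have $\partial_\beta\Delta\in\mathfrak{mj}+\mathfrak{jm}$. So the $\partial_\alpha(\Psi+t\Delta)$ differ from the $\partial_\alpha\Psi$ by an invertible matrix over $F\otimes F^{op}$. It follows that
$$\Delta=\sum\operatorname{tr}\big(u_\alpha(t)\,\partial_\alpha(\Psi+t\Delta)\big),$$
where $u_\alpha(t)\in\mathfrak m^2$ has coefficients polynomial in $t$. The flow of the vector field $-u(t)$ identifies $\Psi+\Delta$ with $\Psi$. ∎

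## 5. Proof of Theorem A

Let $L\subset\mathbb C^3$ be an oriented Lagrangian; it is automatically spin. Replacing $L$ by the graph of a small closed $1$-form and rescaling, we may assume that all symplectic areas are integers. Setting the Maslov variable equal to $1$, the filtered $A_\infty$-algebra of $L$ becomes a curved $\mathbb Z/2$-graded $A_\infty$-algebra over $\mathbb C[[T]]$. It is an invariant of $L$ up to filtered homotopy equivalence [FOOO, Theorem A], [F2]. We use two known facts about it.

**(I) Cyclic symmetry** [F2, Theorem 1.1]. *The algebra has a model $(H[[T]],m_k)$ on $H=H^*(L;\mathbb C)$ that is strictly unital and cyclic for the Poincaré pairing. Modulo $T$ it is the minimal model of the de Rham algebra given by Hodge theory.*

**(II) Displaceability.** *For some $E\ge0$, the $0$-cochain $T^E\mathbf 1$ is a Hochschild coboundary.*

Property (II) is invariant under filtered homotopy equivalence. It follows from the Hamiltonian invariance of the Floer bimodule, which is proved without any unobstructedness hypothesis in [FOOO, §5.3]; compare [Cho, Corollary 6.8]. In the de Rham model it is the image of Irie's theorem. With trivial coefficients, the construction recalled in §6 gives a Hochschild identity $\delta Y=Z$, where $Y$ has a pole of finite order in $T$. The class of $Z$ is invertible, because its constant term is $\pm\mathbf 1$.

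Normalized Hochschild cochains form a quasi-isomorphic subcomplex. This is standard modulo $T$, and follows over $\mathbb C[[T]]$ by completeness. So we may write $T^E\mathbf 1=\delta Y$ with $Y$ normalized.

Now suppose that $L$ is as in Theorem A.

**A bounding cochain.** Put $b=\sum a_\alpha x_\alpha\in H^1\otimes F[[T]]$. Cyclic symmetry gives
$$m(b):=\sum_km_k(b,\dots,b)=\mathbf 1\,c+\sum_\alpha a_\alpha^*\,\partial_\alpha\Phi,$$
where $c\in F[[T]]$ and
$$\Phi=\sum_k\frac{\operatorname{tr}\langle m_k(b,\dots,b),b\rangle}{k+1}.$$
Modulo $T$ we have $\Phi(x)=\pm\Phi_L(\pm x)$, depending on sign conventions. By §4, Theorem 3.1 applies after a change of variables. Choosing the basis $a_\alpha$ suitably, we may take this change to be the identity modulo $\mathfrak m^2$, so that conclusion (c) holds for the original $x_\alpha$. Let $\mathcal Q$ and $q$ be as in that theorem.

For a complete $\mathcal Q$-bimodule $\mathcal M$, define $\mathfrak d$ on $H\otimes\mathcal M$ by
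$$\mathfrak d z=\sum m_k(b,\dots,b,z,b,\dots,b).$$
Over $\mathcal Q$ we have $m(b)=\mathbf 1c$. The $A_\infty$ relations and unitality give
$$0=\mathfrak d(\mathbf 1c)=\pm\sum a_\alpha[x_\alpha,c].$$
So $c$ is central in $\mathcal Q$. By Theorem 3.1(b) it equals a scalar $c_0\in\mathbb C[[T]]$ there. Thus $b$ is a weak bounding cochain, and $\mathfrak d^2=0$ for every $\mathcal M$.

**A functional vanishing on coboundaries.** By Theorem 3.1(a), there are $\xi_\alpha\in F[[T]]\otimes F[[T]]$ with
$$T^q(c-c_0)=\sum\xi_\alpha\cdot\partial_\alpha\Phi\quad\text{in }F[[T]].\tag{5.1}$$
Define $\ell:H^{\rm even}\otimes\mathcal M\to\mathcal M$ by
$$\ell\Big(\mathbf 1z_0+\sum a_\alpha^*z_\alpha\Big)=T^qz_0-\sum\xi_\alpha\cdot z_\alpha .$$
We claim that $\ell\mathfrak d=0$.

On $H^1\otimes\mathcal M$, the map $\mathfrak d$ is the derivative of $m(b)$ with respect to the $x_\alpha$. Differentiate (5.1), and use that $\partial_\alpha\Phi$ acts as zero on $\mathcal M$. This gives $\ell\mathfrak d=0$ on $H^1\otimes\mathcal M$.

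On $H^3\otimes\mathcal M$, the map $\ell\mathfrak d$ is the action of an element $\nu\in\mathcal Q\otimes\mathcal Q$ that does not depend on $\mathcal M$. Take $\mathcal M=\mathcal Q\otimes\mathcal Q$ and $z=a_\alpha^*(1\otimes1)$. By cyclicity and unitality, only $m_2$ contributes to $\langle\mathfrak dz,\mathbf 1\rangle$, and it contributes the Poincaré pairing. So the $H^3$-component of $\mathfrak dz$ is $\pm(x_\alpha\otimes1\pm1\otimes x_\alpha)$. Hence
$$0=\ell\mathfrak d(\mathfrak dz)=\pm\nu\cdot(x_\alpha\otimes1\pm1\otimes x_\alpha).$$
By Theorem 3.1(c), $\nu=0$. This proves the claim.

**The contradiction.** Take $\mathcal M=\mathcal Q$ and evaluate $\delta Y=T^E\mathbf 1$ on $b$. The terms in which $m(b)=c_0\mathbf 1$ is inserted into $Y$ vanish, because $Y$ is normalized. So
$$\mathfrak d\Big(\sum_kY_k(b,\dots,b)\Big)=\pm T^E\mathbf 1 .$$
Applying $\ell$ gives $T^{q+E}=0$ in $\mathcal Q$. But $\mathcal Q$ is nonzero and torsion-free. This proves Theorem A. ∎

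## 6. Proof of Theorem B

Here we use Irie's chain-level theorem [I, Theorem 5.1]. Let $L\subset\mathbb C^n$ be a closed oriented spin Lagrangian with Maslov class $\mu$. The theorem provides de Rham chains $x(a,k)$, $y(a,k)$, $z(a,k)$ on the space of loops of class $a\in H_1(L;\mathbb Z)$ with $k+1$ marked points. They satisfy
$$\partial x-\tfrac12[x,x]=0,\qquad\partial y-[x,y]=z$$
in the completion by area, and have the following properties.

- Their dimensions are $n+\mu(a)+k$ plus $-2$, $1$, $0$ respectively.
- All terms of $x$ and $z$ have positive area, except the $x(0,k)$ with $k\ge2$ and the $z(0,k)$.
- The cycles $x(0,2)$ and $z(0,0)$ represent $\pm$ the class of constant loops.

Let $L=M\#N$ be embedded, again with integral areas, and let $G=\pi_1M$. Since $b_1(N)=0$, the class $\mu$ factors through $G$. It grades $\mathbb RG$ in even degrees.

**The local system.** Regard $\mathbb RG$ as a local system on $L$, and let $\operatorname{End}_j$ be the local system of its endomorphisms of degree $j$. Put
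$$\mathcal A=\bigoplus_j\Omega^*(L;\operatorname{End}_j),$$
graded by form degree plus $j$.

The $G$-cover of $L$ is the contractible manifold $\tilde M$ summed with copies of $N$, so it is $\mathbb R$-acyclic. By Shapiro's lemma, $H^{>0}(L;\operatorname{End}\mathbb RG)=0$. Each $\operatorname{End}_j$ is a direct summand of $\operatorname{End}\mathbb RG$. Therefore $H^*(\mathcal A)=(\mathbb RG)^{op}$, which lies in even degrees.

A de Rham chain $(U,\varphi,\omega)$ of marked loops defines an operation on $\mathcal A$:
$$(\eta_1,\dots,\eta_k)\mapsto\pm(\mathrm{ev}_0)_!\big(\omega\wedge\tau_0\,\mathrm{ev}_1^*\eta_1\,\tau_1\cdots\mathrm{ev}_k^*\eta_k\,\tau_k\big).$$
Here $\tau_i$ is parallel transport along the $i$th arc. With the usual signs, this assignment takes $\partial$ to the commutator with $d$, and concatenation to composition. The $\tau_i$ are locally constant and multiplicative, so the verification is the same as for trivial coefficients.

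We fix the sign of the grading so that loops of class $a$ raise $j$ by $\mu(a)$. Then $x$ defines a $\mathbb Z$-graded curved $A_\infty$-structure $m$ on $\mathcal A[[T]]$. Modulo $T$, we have $m_0=0$ and $m_1=\pm d$, and $m_2$ induces $\pm$ the product on cohomology. The chains $y,z$ define Hochschild cochains with $\delta Y=Z$. The cochain $Y$ has a pole of finite order in $T$, and $Z_0$ represents $\pm1$ modulo $T$.

**Claim.** *$\mathbb RG$ has a nonzero central element of degree $2$.*

Suppose not. We construct $b\in T\mathcal A^1[[T]]$ with $m(b)=0$, order by order. Assume $m(b)\equiv T^eo\pmod{T^{e+1}}$, and define $\mathfrak d$ as in §5. Then $o$ is closed, and $\mathfrak d^2\equiv0\pmod{T^e}$.

Since $H^{\rm odd}(\mathcal A)=0$, every closed even $\eta_0$ extends to an $\eta$ with $\mathfrak d\eta\equiv0\pmod{T^e}$. The coefficient of $T^e$ in $\mathfrak d^2\eta$ is then exact. By the $A_\infty$ relations, it represents $\pm$ the commutator of $[o]$ and $[\eta_0]$. So $[o]$ is central of degree $2$, hence zero, and we can correct $b$ at order $T^e$.

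With $m(b)=0$, evaluating $\delta Y=Z$ on $b$ gives $\mathfrak d\,Y(b)=\pm Z(b)$. If $Y(b)$ has a pole, its leading coefficient is closed and odd, hence exact. So we can remove the pole by subtracting $\mathfrak d$-coboundaries. Setting $T=0$ then shows that $1$ is exact in $\mathcal A$. This contradiction proves the claim.

**Conclusion.** An element $\gamma$ in the support of this central element has a centralizer $C$ of finite index in $G$, and $|\mu(\gamma)|=2$. Let $K=\ker\mu\subset G$. As $\mu$ takes even values, $C=\langle\gamma\rangle\times(C\cap K)$. So $C\cap K$ is finitely generated, and hence so is $K$.

The manifold $M$ is irreducible, being aspherical. By Stallings' theorem [St], it fibres over $S^1$ with fibre a closed oriented surface $\Sigma$, where $\pi_1\Sigma=K$. The monodromy acts by conjugation by $\gamma^{\pm1}$, so it fixes the finite-index subgroup $C\cap K$ pointwise. Roots in $K$ are unique, so it fixes all of $K$. The monodromy is therefore isotopic to the identity, and $M\cong S^1\times\Sigma$. ∎

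## References

- [Ag] I. Agol, The virtual Haken conjecture, *Doc. Math.* 18 (2013).
- [An] D. Anick, Inert sets and the Lie algebra associated to a group, *J. Algebra* 111 (1987).
- [ATV] M. Artin, J. Tate, M. Van den Bergh, Some algebras associated to automorphisms of elliptic curves, *The Grothendieck Festschrift* I (1990).
- [Ch] K.-T. Chen, Iterated path integrals, *Bull. AMS* 83 (1977).
- [Cho] C.-H. Cho, On the obstructed Lagrangian Floer theory, arXiv:0909.1251.
- [CHL] C.-H. Cho, H. Hong, S.-C. Lau, Noncommutative homological mirror functor, *Mem. AMS* (2021).
- [Co1] P. M. Cohn, On the embedding of rings in skew fields, *Proc. LMS* 11 (1961).
- [Co2] P. M. Cohn, *Skew Fields*, Cambridge University Press, 1995.
- [D] M. Damian, On the topology of monotone Lagrangian submanifolds, *Ann. Sci. ENS* 48 (2015).
- [EEMS] T. Ekholm, Y. Eliashberg, E. Murphy, I. Smith, Constructing exact Lagrangian immersions with few double points, *GAFA* 23 (2013).
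- [EK] J. Evans, J. Kędra, Remarks on monotone Lagrangians in $\mathbb C^n$, *Math. Res. Lett.* 21 (2014).
- [F1] K. Fukaya, Application of Floer homology of Lagrangian submanifolds to symplectic topology, in *Morse Theoretic Methods in Nonlinear Analysis and in Symplectic Topology*, Springer, 2006.
- [F2] K. Fukaya, Cyclic symmetry and adic convergence in Lagrangian Floer theory, *Kyoto J. Math.* 50 (2010).
- [FOOO] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Lagrangian Intersection Floer Theory: Anomaly and Obstruction*, AMS/IP, 2009.
- [I] K. Irie, Chain level loop bracket and pseudo-holomorphic disks, *J. Topol.* 13 (2020). Numbering as in arXiv:1801.04633.
- [Q] D. Quillen, On the associated graded ring of a group ring, *J. Algebra* 10 (1968).
- [SL1] S. Li, The topology of Lagrangian submanifolds via open-closed string topology, arXiv:2604.08481.
- [SL2] S. Li, Floer theory on based loops and fundamental groups of Lagrangians in $\mathbb C^n$, arXiv:2611.06574.
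- [St] J. Stallings, On fibering certain 3-manifolds, in *Topology of 3-Manifolds and Related Topics*, 1962.
- [YL] Y. Li, Aspherical Lagrangian submanifolds, Audin's conjecture and cyclic dilations, arXiv:2308.05086.
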